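# Congruence RFRS towers for real and complex hyperbolic lattices in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every commensurability class of real hyperbolic arithmetic lattices of simplest type contains a RFRS tower of congruence subgroups. In every Bianchi group, and in $\mathrm O(n,1;\mathbb Z)$ for every $n$, the principal congruence subgroups of levels $3,9,27,\dots$ form such a tower. We also construct congruence RFRS towers in cocompact lattices of $\mathrm{PU}(n,1)$ for every $n$, including all cocompact classes of simplest type over cyclotomic fields. The proof uses the action of the lattice on an abelian scheme carrying a line bundle of index one.

## 1. Introduction

For a group $\Gamma$, put $\Gamma_r=\ker(\Gamma\to H_1(\Gamma;\mathbb Q))$. Any homomorphism $\Gamma\to\Gamma'$ maps $\Gamma_r$ into $\Gamma'_r$, and any homomorphism to a torsion-free abelian group kills $\Gamma_r$. A *RFRS tower* is a chain $\Gamma_0\ge\Gamma_1\ge\cdots$ of finite-index subgroups of $\Gamma_0$ with trivial intersection such that $(\Gamma_j)_r\le\Gamma_{j+1}$ for all $j$. Agol [Ag] introduced this condition as a criterion for virtual fibering.

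### Previous results

Agol and Stover [AS] constructed RFRS towers of congruence subgroups in the following groups:

* the Bianchi groups $\mathrm{PSL}_2(\mathcal O_d)$ with $d\not\equiv-1\pmod 8$, and also, using known principal congruence link complements, those with $d=7,15,23,31,47,71$;
* $\mathrm O(4,1;\mathbb Z)$, and hence the arithmetic groups that virtually embed in it;
* one cocompact lattice in $\mathrm{PU}(2,1)$, defined over $\mathbb Q(\zeta_5)$.

Their criterion requires a congruence subgroup whose first homology has no $p$-torsion, and this is checked example by example.

Real hyperbolic lattices of simplest type are virtually RFRS by Bergeron–Haglund–Wise [BHW], but that argument does not give congruence towers. Cocompact complex hyperbolic lattices of simplest type are known to virtually algebraically fiber (see Llosa Isenrich–Py [LP]), by methods that do not prove RFRS. To my knowledge, [AS] is still the state of the art both for congruence RFRS towers and for the RFRS property of lattices in $\mathrm{PU}(n,1)$, $n\ge2$.

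### New results

A *Lorentzian lattice* will mean a finitely generated projective module $L$ over the integers of a totally real field or a CM field, with a nondegenerate integral symmetric or Hermitian form, respectively. The form must have signature $(n,1)$ at one infinite place and be positive definite at all the others. The arithmetic lattices *of simplest type* in $\mathrm{PO}(n,1)$ and $\mathrm{PU}(n,1)$ are those commensurable with the images of the isometry groups $\mathrm O(L)$ and $\mathrm U(L)$.

Write $L^\vee$ for the dual lattice. For a nonzero ideal $\mathfrak a$, define the normal congruence subgroup
$$\Gamma_L(\mathfrak a)=\{\gamma\text{ an isometry of }L:\ (\gamma-1)L^\vee\subset\mathfrak aL\}.$$
If $L$ is unimodular, this is the usual principal congruence subgroup.

**Theorem A.** *Let $L$ be a Lorentzian lattice over $\mathbb Z$. Then*
$$\Gamma_L(N)_r\le\Gamma_L(3N)\ \text{ if }3\mid N,\qquad \Gamma_L(N)_r\le\Gamma_L(2N)\ \text{ if }4\mid N.\tag{1}$$
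*Moreover:*

1. *For every $n$, the principal congruence subgroups of $\mathrm O(n,1;\mathbb Z)$ of levels $3,9,27,\dots$ form a RFRS tower. So do those of levels $4,8,16,\dots$.*
2. *For every Lorentzian lattice $L$ over any totally real field, $\mathrm O(L)$ contains a RFRS tower of congruence subgroups.*
3. *For every imaginary quadratic field, the principal congruence subgroups of $\mathrm{SL}_2(\mathcal O_d)$ of levels $3,9,27,\dots$ form a RFRS tower.*

**Theorem B.** *Let $E$ be a CM field with maximal real subfield $F$. Suppose that some prime $p$ ramifies in $F$, and that $E$ contains a primitive $p$-th root of unity if $p$ is odd, or $\sqrt{-1}$ if $p=2$. Then for every Lorentzian lattice $L$ over $\mathcal O_E$, of any rank, $\mathrm U(L)$ contains a RFRS tower of congruence subgroups.*

*The hypothesis holds whenever $E$ contains more than six roots of unity.*

Groups in a RFRS tower are torsion-free, so all these towers embed in the corresponding projective groups.

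**Corollary.**

1. *For $n\ge3$, every commensurability class of simplest type in $\mathrm{PO}(n,1)$ contains a congruence subgroup that maps onto $\mathbb Z$ with finitely generated kernel.*
2. *For every Bianchi orbifold, the principal congruence cover of level $3^k$ fibers over the circle for all large $k$.*
3. *For $n\ge2$, a lattice of simplest type in $\mathrm{PU}(n,1)$ over a cyclotomic field $E$ is virtually RFRS if and only if it is cocompact.*

Part 1 answers the question of Baker and Reid recorded as Question 1 of [AS] for all real hyperbolic classes of simplest type with $n\ge 3$. Theorem A also addresses Question 4 of [AS], which asks when the principal congruence tower is itself RFRS. We do not treat lattices that are not of simplest type, or CM fields outside Theorem B.

Both theorems follow from one statement. Throughout the paper, either $m=p$ is an odd prime, or $m=4$ and $p=2$. Put
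$$\zeta=e^{2\pi i/m},\qquad K=\mathbb Q(\zeta),\qquad \mathfrak o=\mathbb Z[\zeta].$$
Let $\mathfrak s\subset\mathfrak o$ be the ideal with $\mathfrak s^2=(m)$. Thus $\mathfrak s=(1-\zeta)^{(p-1)/2}$ for odd $m$, and $\mathfrak s=(2)$ for $m=4$.

**Theorem C.** *Let $(\Lambda,h)$ be a Lorentzian lattice over $\mathfrak o$ with $h(\Lambda,\Lambda)\subset m\mathfrak o$, and let $\Delta\le\Gamma_\Lambda(1)$. If $m=4$, assume also that*
$$\operatorname{Im}h(\gamma v,v)\in2\mathbb Z\qquad\text{for all }\gamma\in\Delta,\ v\in\Lambda^\vee.\tag{2}$$
*Then $\Delta_r\le\Gamma_\Lambda(\mathfrak s)$.*

### Method

The group $\Delta$ acts on an abelian scheme $A$ over a discrete valuation ring of residue characteristic $p$. It preserves a line bundle $\mathcal L$ whose only nonzero cohomology group is $H^1$. This is where the signature enters.

From this action we obtain a homomorphism from $\Delta$ to a torsion-free abelian group. It plays the role of the theta classes of Kazhdan and of Kudla–Millson, but it is defined integrally. The automorphism $\zeta$ acts wildly on the special fibre of $A$. A localization argument in the style of Smith theory then shows that the homomorphism detects the congruence quotient $\Delta/(\Delta\cap\Gamma_\Lambda(\mathfrak s))$.

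We use standard facts about abelian varieties from [Mu]: the Appell–Humbert theorem, the index theorem and theta groups. The other two inputs, the holomorphic Lefschetz formula and the Gauss–Milgram formula, are stated in §4.3.

Below, $R$ is the localization, at a prime above $p$, of the integers of a number field $k$ with $K\subset k\subset\mathbb C$. We take $k$ large enough that the finitely many objects we choose are defined over it.

## 2. A trace lemma

Let $o$ be a closed point of an $R$-scheme $X$, and let $\mathcal F$ be a Zariski sheaf of $R$-modules. Let $\mathcal F_!$ be the kernel of the surjection from $\mathcal F$ to the skyscraper sheaf at $o$ whose value is the stalk $\mathcal F_o$. The functor $\mathcal F\mapsto\mathcal F_!$ is exact, and it does not change $H^j$ for $j\ge2$.

Put $\widetilde H(X,\mathcal F)=H^1(X,\mathcal F_!)$. There is an exact sequence
$$H^0(X,\mathcal F)\to\mathcal F_o\xrightarrow{\ \delta\ }\widetilde H(X,\mathcal F)\to H^1(X,\mathcal F)\to0,\tag{3}$$
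which is natural in $\mathcal F$ and under pullback by pointed morphisms.

For an automorphism $\sigma$ of order $m$ and an element $\chi\in R$ with $\chi^m=1$, write
$$T_\chi=\sum_{j=0}^{m-1}\chi^{-j}(\sigma^*)^j.$$

**Lemma 1.** *Let $X$ be projective over $R$, and let $G=\langle\sigma\rangle\cong\mathbb Z/m$ act on $X$ over $R$, fixing $o$. Suppose that each nontrivial element of $G$ has finitely many fixed points on the geometric special fibre. Let $\mathcal L$ be a $G$-equivariant line bundle with $H^j(X,\mathcal L)=0$ for all $j\ge2$.*

*If $s\in\mathcal L_o$ satisfies $\sigma^*s=\chi s$, then $\delta(s)\in T_\chi\widetilde H(X,\mathcal L)$.*

*Proof.* Let $q:X\to Y=X/G$ be the quotient map, which is finite. Put $\mathcal F=q_*\mathcal L$, and use $q(o)$ as base point of $Y$. Since $o$ is the only point above $q(o)$, we have $\mathcal F_{q(o)}=\mathcal L_o$. Also $H^j(Y,\mathcal F)=0$ for $j\ge2$.

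The endomorphisms $T=T_\chi$ and $D=\sigma^*-\chi$ of $\mathcal F$ satisfy $TD=DT=0$. The coherent sheaves $\ker D/\operatorname{im}T$ and $\ker T/\operatorname{im}D$ are the Tate cohomology sheaves of $G$, for the action twisted by $\chi^{-1}$. They are killed by $m$, so they vanish on the generic fibre. They also vanish wherever $q$ is a $G$-torsor, because there $q_*\mathcal O_X$ locally contains an element of trace $1$. Hence both are supported at finitely many closed points.

For $j\ge2$ it follows that
$$H^j(\ker T)\cong H^j(\operatorname{im}D)\cong H^{j+1}(\ker D)\cong H^{j+1}(\operatorname{im}T)\cong H^{j+2}(\ker T).$$
Cohomology on $Y$ vanishes in large degrees, so $H^2(\ker T)=0$. Consequently both maps in
$$\widetilde H(Y,\mathcal F)\xrightarrow{\ T\ }\widetilde H(Y,\operatorname{im}T)\longrightarrow\widetilde H(Y,\ker D)$$
are surjective: the first because $H^2((\ker T)_!)=0$, and the second because $\ker D/\operatorname{im}T$ has finite support.

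The germ $s$ lies in the stalk of $\ker D$. So its boundary in $\widetilde H(Y,\mathcal F)$ comes from $\widetilde H(Y,\ker D)$, and therefore lies in $T\widetilde H(Y,\mathcal F)$. Pulling back by $q$ proves the lemma. ∎

## 3. An eigenfunction on a CM abelian scheme

For an abelian scheme $J$ over $R$, the base point $o$ is the origin of the special fibre. Let $I\subset\mathcal O_{J,o}$ be the ideal of the zero section. Put $\omega_J=I/I^2$, and write $df\in\omega_J$ for the class of $f\in I$.

**Lemma 2.** *There is a principally polarized abelian scheme $J/R$ of dimension $[K:\mathbb Q]/2$, with an action $\alpha\mapsto[\alpha]$ of $\mathfrak o$, such that $\sigma=[\zeta]$ preserves the polarization. Moreover, there are a primitive $m$-th root of unity $\chi$ and a germ $f\in I$ with $\sigma^*f=\chi f$ such that, for $\alpha\in\mathfrak o$,*
$$[\alpha]^*df\in T_\chi\omega_J\quad\Longrightarrow\quad\alpha\in\mathfrak s.\tag{4}$$

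*Proof.* We will construct $J$, $\chi$ and $f$ together with a quotient $R\,dt$ of $\omega_J$, free of rank one, such that

$(*)$ $\sigma^*$ acts on $R\,dt$ by $\chi$, and the image of $df$ generates $\mathfrak sR\,dt$.

This implies (4). Indeed, let $\tau$ be the automorphism of $\mathfrak o$ with $\tau(\zeta)=\chi$. On $R\,dt$, the operator $[\alpha]^*$ acts by $\tau(\alpha)$ and $T_\chi$ acts by $m$. So the hypothesis of (4) gives $\tau(\alpha)\mathfrak sR\subset\mathfrak s^2R$. Since $\mathfrak s$ is a power of the unique prime of $\mathfrak o$ above $p$, we get $\alpha\in\mathfrak s$.

*The case $m=4$.* Let $J$ be an elliptic curve with $j$-invariant $1728$. It has good reduction once $k$ is large, and it has an automorphism $\sigma$ with $\sigma^2=-1$. Choose $P\in J(R)$ of order $3$. The divisor
$$[2]^*(0)-\sum_{j=0}^3(\sigma^jP)$$
has degree zero and sum zero on the generic fibre. The special fibre is an integral principal divisor, so the displayed divisor is the divisor on $J$ of a rational function $f$. It is $\sigma$-invariant, so $\sigma^*f=\chi f$ for some $\chi\in R^\times$.

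The sections $\sigma^jP$ avoid $o$, because the residue characteristic is $2$. So if $t$ generates $I$, then $f$ is a unit times $[2]^*t$ in $\mathcal O_{J,o}$. Thus $df\in2R^\times dt$. It follows that $\sigma^*dt=\chi\,dt$ and $\chi^2=-1$, which proves $(*)$.

*The case $m=p$ odd.* Put $g=(p-1)/2$, $\varpi=\zeta-1$ and $a_j=(\zeta^j-1)/\varpi$. Since $a_j\equiv j\pmod\varpi$, the equation
$$y^2=\prod_{j=0}^{p-1}(x-a_j)$$
defines a smooth projective curve $C/R$ of genus $g$, with a section $\infty$. Since $\zeta a_j+1=a_{j+1}$, the map $\sigma(x,y)=(\zeta x+1,y)$ is an automorphism of order $p$. On the special fibre its nontrivial powers fix only the point $o$ at infinity.

The function $t=x^g/y$ is a local parameter along $\infty$, and $x^{-1}$ vanishes along $\infty$. Define
$$u=\frac{(1+\varpi x)^g}{y}=(x^{-1}+\varpi)^g\,t\ \in\mathcal O_{C,o}.$$
We have $\sigma^*(1+\varpi x)=\zeta(1+\varpi x)$, so $\sigma^*u=\chi u$ with $\chi=\zeta^g$. In the cotangent line along $\infty$ we have $du=\varpi^gdt$, and hence $\sigma^*dt=\chi\,dt$.

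Let $J$ be the Jacobian of $C$, and let $\iota:C\hookrightarrow J$ be the Abel–Jacobi embedding based at $\infty$. It is $\sigma$-equivariant, and $\sigma$ preserves the canonical polarization. The quotient of the generic fibre of $C$ by $\sigma$ is the $y$-line, so $\sum_j\sigma^j=0$ on $J$. This gives the action of $\mathfrak o$. The line $R\,dt$ is a quotient of $\omega_J$ via $\iota^*$. To prove $(*)$, it remains to extend $u$ to a $\chi$-eigenfunction on $J$.

Each primitive $p$-th root of unity occurs exactly once as an eigenvalue of $\sigma^*$ on $H^1(J(\mathbb C),\mathbb C)$. The eigenvalue $\chi$ occurs on $\omega_J\otimes\mathbb C=H^{1,0}$, so it does not occur on $H^{0,1}$. Hence $T_\chi$ kills the free $R$-module $H^1(J,\mathcal O_J)$.

By Lemma 1 applied to $(C,\mathcal O_C)$, we have $\delta(u)=T_\chi w$ for some $w\in\widetilde H(C,\mathcal O_C)$. The map $\iota^*$ is surjective on the local rings at $o$ and is an isomorphism on $H^1(\mathcal O)$. By (3), $w$ therefore lifts to some $\tilde w\in\widetilde H(J,\mathcal O_J)$.

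Since $T_\chi$ kills $H^1(J,\mathcal O_J)$, we can write $T_\chi\tilde w=\delta(f)$ with $f\in\mathcal O_{J,o}$. On both $J$ and $C$, the kernel of $\delta$ consists of the constants. So we may take $f\in I$. Then $\sigma^*f-\chi f$ and $\iota^*f-u$ are killed by $\delta$ and vanish along the base sections, so both are zero. ∎

## 4. Proof of Theorem C

Choose an ideal $\mathfrak a\subset\mathfrak o$ such that $\Lambda\oplus\mathfrak a$ is free. Give $\mathfrak a$ the form $mx\bar y$, and let $\Delta$ act trivially on it. Passing to the orthogonal sum changes neither the hypotheses nor the conclusion. So we may assume
$$\Lambda=\mathfrak o^\ell,\qquad h(x,y)=\bar y^{\,t}Sx,\qquad S=\bar S^{\,t}\in mM_\ell(\mathfrak o).$$
Then $\Lambda^\vee=S^{-1}\Lambda$, so each $\gamma\in\Delta$ has the form
$$\gamma=1+BS,\qquad B\in M_\ell(\mathfrak o).\tag{5}$$
We must show that $B\in M_\ell(\mathfrak s)$ when $\gamma\in\Delta_r$.

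### 4.1. The abelian scheme and the line bundle

Let $A=J^\ell$, with $J$ as in Lemma 2. The ring $M_\ell(\mathfrak o)$ acts on $A$. The scalars $\sigma=[\zeta]$ and $-1$ are central elements of $\mathrm U(\Lambda)$. Each $\sigma^j-1$ with $0<j<m$ is an isogeny, so the fixed point hypothesis of Lemma 1 holds.

The endomorphism $S$ is also an isogeny, so it is finite and flat. Let $Z=\ker S$, a finite flat $R$-scheme. By (5), $\Delta$ acts trivially on $Z$.

Write $A(\mathbb C)=V/\Pi$. Let $\Psi_1$ be the positive Hermitian form on $V$ given by the product principal polarization. The $\Psi_1$-adjoint of a matrix in $M_\ell(\mathfrak o)$ is its conjugate transpose. Therefore
$$\Psi(v,v')=\Psi_1(Sv,v')$$
is a Hermitian form preserved by $\mathrm U(\Lambda)$. Its imaginary part $\psi$ takes values in $m\mathbb Z$ on $\Pi$, and the $\psi$-dual of $\Pi$ is $S^{-1}\Pi$.

Decompose $V$ into eigenspaces of $\sigma$. This identifies $\Psi$ with the orthogonal sum of the forms $\tau(S)$, with one embedding $\tau$ for each infinite place of $K$. Hence **$\Psi$ is nondegenerate and has exactly one negative eigenvalue.**

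Choose a symmetric line bundle $\mathcal M$ with Hermitian form $\Psi/m$. We can choose it over $\overline{\mathbb Q}$, since the Néron–Severi group does not change from $\overline{\mathbb Q}$ to $\mathbb C$. For large $k$ it is defined over $k$, and it then extends to the regular scheme $A$. Put
$$\mathcal L=\bigotimes_{j=0}^{m-1}(\sigma^j)^*\mathcal M.$$
Its Appell–Humbert data are $(\Psi,\varepsilon)$, where $\varepsilon(\lambda)=\prod_j\varepsilon_{\mathcal M}(\sigma^j\lambda)\in\{\pm1\}$.

We claim that $\varepsilon$ is invariant under every $\beta\in\mathrm U(\Lambda)$. If $m=4$, then $\varepsilon=1$, because $\varepsilon_{\mathcal M}(-\lambda)=\varepsilon_{\mathcal M}(\lambda)$. If $m$ is odd, then $(\varepsilon\circ\beta)/\varepsilon$ is a $\sigma$-invariant character $\Pi\to\{\pm1\}$, and we use the following observation.

$(**)$ For odd $m$, a $\sigma$-invariant character $c$ of an $\mathfrak o$-module with values in $\{\pm1\}$ is trivial. Indeed, $c(x)=c(x)^m=c(\sum_j\sigma^jx)=1$.

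The map $\operatorname{Pic}A\to\operatorname{Pic}A_{\mathbb C}$ is injective, so $\beta^*\mathcal L\cong\mathcal L$ for every $\beta\in\mathrm U(\Lambda)$. There is a unique such isomorphism that is the identity along the zero section. These isomorphisms define an action of $\mathrm U(\Lambda)$ on $\mathcal L$.

For $\sigma$, this action is the cyclic permutation of the tensor factors. So if $e_0$ generates $\mathcal M_o$, then $e=\bigotimes_j(\sigma^j)^*e_0$ generates $\mathcal L_o$ and satisfies
$$\sigma^*e=e.$$

By the index theorem [Mu, §16], a line bundle with nonzero Euler characteristic on an abelian variety has exactly one nonzero cohomology group. Over $\mathbb C$, its degree is the number of negative eigenvalues of the Hermitian form. For $\mathcal L_{\mathbb C}$ the degree is therefore $1$, and the dimension is $|Z(\mathbb C)|^{1/2}$. Constancy of the Euler characteristic and semicontinuity show that the degree is also $1$ on the special fibre. By cohomology and base change,
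$$H^j(A,\mathcal L)=0\ \ (j\ne1),\qquad H:=H^1(A,\mathcal L)\text{ is a nonzero free }R\text{-module}.$$

Thus Lemma 1 applies to $(A,\mathcal L)$. Writing $\widetilde H=\widetilde H(A,\mathcal L)$, the sequence (3) becomes a $\mathrm U(\Lambda)$-equivariant exact sequence
$$0\to\mathcal L_o\xrightarrow{\ \delta\ }\widetilde H\to H\to0.\tag{6}$$

### 4.2. The group $\Delta$ acts trivially on $\mathcal L|_Z$

The bundle $\mathcal L_{\mathbb C}$ is the quotient of $V\times\mathbb C$ by the action
$$\lambda\cdot(v,z)=\bigl(v+\lambda,\ \varepsilon(\lambda)\,e^{\pi\Psi(v,\lambda)+\frac\pi2\Psi(\lambda,\lambda)}z\bigr),\qquad\lambda\in\Pi,$$
where $\varepsilon(\lambda+\lambda')=\varepsilon(\lambda)\varepsilon(\lambda')e^{\pi i\psi(\lambda,\lambda')}$. An element $\beta\in\mathrm U(\Lambda)$ acts by $(v,z)\mapsto(\beta v,z)$.

Suppose that $\beta$ fixes $x=v+\Pi$, and put $\lambda=\beta v-v\in\Pi$. Since $\beta$ preserves $\Psi$, we have $2\operatorname{Re}\Psi(v,\lambda)+\Psi(\lambda,\lambda)=0$. So $\beta$ acts on the fibre over $x$ by the scalar
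$$c_\beta(x)=\varepsilon(\lambda)\,e^{\pi i\psi(\lambda,v)}.\tag{7}$$
In particular, $c_\beta(-x)=c_\beta(\sigma x)=c_\beta(x)$.

For a second fixed point $x'=v'+\Pi$, put $\lambda'=\beta v'-v'$. Invariance of $\psi$ gives $\psi(\lambda,\lambda')+\psi(\lambda,v')+\psi(v,\lambda')=0$. Hence
$$\frac{c_\beta(x+x')}{c_\beta(x)\,c_\beta(x')}=e^{2\pi i\psi(\lambda',v)},\tag{8}$$
which is bimultiplicative in $(x,x')$.

Now let $\gamma\in\Delta$, and restrict $c_\gamma$ to $Z(\mathbb C)=S^{-1}\Pi/\Pi$. For $v\in S^{-1}\Pi$ we have $\psi(\Pi,v)\subset\mathbb Z$. So by (7) and (8), this restriction is a $\sigma$-invariant character with values $\pm1$.

For odd $m$, it is trivial by $(**)$. For $m=4$, we have $\varepsilon=1$, and identifying $H_1(J(\mathbb C),\mathbb Z)$ with $\mathbb Z[i]$ identifies $(\Pi,\psi)$ with $(\Lambda,\pm\operatorname{Im}h)$. So the character is trivial by (2).

Thus $\gamma$ acts on $\mathcal L|_Z$ by a unit of $\mathcal O(Z)$ that equals $1$ on the reduced scheme $Z_{\mathbb C}$. Since $Z$ is flat over $R$, this unit is $1$.

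### 4.3. The group $\Delta$ acts trivially on $H$

The theta group of $\mathcal L_{\mathbb C}$ consists of its bundle automorphisms that cover translations. It is a central extension of $Z(\mathbb C)$ by $\mathbb C^\times$ with nondegenerate commutator pairing [Mu, §23]. Since $H_{\mathbb C}$ has dimension $|Z(\mathbb C)|^{1/2}$, it is an irreducible representation of this Heisenberg group.

Let $\gamma\in\Delta$, and let $\theta$ lie in the theta group. Then $\gamma\theta\gamma^{-1}$ and $\theta$ cover the same translation. By §4.2 they agree on the fibre over $0$, so they are equal. By Schur's lemma, $\gamma^*$ acts on $H$ by a scalar $\kappa(\gamma)$, and $\kappa:\Delta\to R^\times$ is a homomorphism.

**Claim 1.** $\kappa(\gamma)\equiv1\pmod{mR}$.

By Lemma 1, $\delta(e)=T_1w$ for some $w\in\widetilde H$. By (6), $\gamma^*w=\kappa(\gamma)w+\delta(s)$ for some $s\in\mathcal L_o$. Applying $T_1$ gives
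$$\gamma^*e=\kappa(\gamma)e+T_1s.$$
Restrict to the zero section, where $\gamma$ and $\sigma$ act trivially. We get $e(0)=\kappa(\gamma)e(0)+m\,s(0)$. Since $e(0)$ is a generator, the claim follows.

**Claim 2.** $\kappa(\gamma)$ is a root of unity.

The matrix $(\gamma-1)/m$ is integral and $2/m$ is not, so $-1$ is not an eigenvalue of $\gamma$. Put $d=\det(1+\gamma\mid V)\ne0$. The group $M$ of fixed points of $-\gamma$ on $A(\mathbb C)$ is finite, of order $|d|^2$.

Since $\gamma$ preserves $\Psi$, we have $\bar d=\det(1+\gamma^{-1}\mid V)$, so $d/\bar d=\det(\gamma\mid V)$. This is a product of conjugates of $\det_K\gamma$. The latter is an algebraic integer all of whose conjugates have absolute value $1$, so it is a root of unity. Thus $d$ is $|M|^{1/2}$ times a root of unity.

The holomorphic Lefschetz formula [AB] says that, for an automorphism $\beta$ of $(A_{\mathbb C},\mathcal L_{\mathbb C})$ with nondegenerate fixed points,
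$$\sum_j(-1)^j\operatorname{tr}(\beta^*\mid H^j)=\sum_{\beta x=x}\frac{c_\beta(x)^{-1}}{\det(1-d\beta_x)}.$$
Let $t_0\in\mathbb Z$ be the trace of the involution $(-1)^*$ on $H$. Taking $\beta=-\gamma$ gives
$$-\kappa(\gamma)\,t_0=\frac1d\sum_{x\in M}c_{-\gamma}(x)^{-1}.\tag{9}$$

For $\gamma=1$, the sum runs over the $2$-torsion points, and its terms are the signs $\varepsilon(2v)$. If $m=4$, they all equal $1$. If $m$ is odd, then $\sigma$ permutes the nonzero $2$-torsion points freely, so the sum is $\equiv1\pmod p$. In both cases $t_0\ne0$. Hence the sum in (9) is nonzero for every $\gamma\in\Delta$.

We now use the Gauss–Milgram formula [MH, Appendix 4], in the following form. Let $c:M\to\mathbb C^\times$ be an even function on a finite abelian group such that $c(x+x')/c(x)c(x')$ is bimultiplicative, with radical $M_0$. If $c|_{M_0}\neq1$, then $\sum_Mc=0$. Otherwise $c$ descends to a nondegenerate quadratic form on $M/M_0$, and $\sum_Mc$ is $(|M||M_0|)^{1/2}$ times an eighth root of unity.

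By (8), this applies to the sum in (9). We conclude that
$$\kappa(\gamma)=\frac{|M_0|^{1/2}}{|t_0|}\times(\text{a root of unity}).$$
In particular, the homomorphism $|\kappa|:\Delta\to\mathbb R_{>0}$ is bounded below by $1/|t_0|$, so it is trivial. This proves Claim 2.

Because $m$ is an odd prime or $4$, the group $1+mR$ is torsion-free. The two claims therefore give $\kappa=1$.

### 4.4. A torsion-free abelian quotient of $\Delta$

Let $I$ and $I_Z$ be the ideals in $\mathcal O_{A,o}$ of the zero section and of $Z$. Put
$$Q=\mathcal L_o/I_Z\mathcal L_o,\qquad W=\widetilde H/\delta(I_Z\mathcal L_o).$$
From (6) we obtain an exact sequence of $\Delta$-modules
$$0\to Q\to W\to H\to0.$$
By §§4.2–4.3, $\Delta$ acts trivially on $Q$ and on $H$. Hence $\gamma\mapsto\gamma^*-1$ is a homomorphism
$$\Delta\longrightarrow\operatorname{Hom}_R(H,Q).$$
Since $Z$ is flat over $R$, the target is a torsion-free abelian group. So $\Delta_r$ acts trivially on $W$. That is,
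$$(\gamma^*-1)\widetilde H\subset\delta(I_Z\mathcal L_o)\qquad\text{for all }\gamma\in\Delta_r.\tag{10}$$

### 4.5. The congruence

Let $\gamma=1+BS\in\Delta_r$, and fix indices $a,b$. Take $f$ and $\chi$ from Lemma 2, and let $u\in I$ be the pullback of $f$ by the $a$-th projection $A\to J$.

We have $\sigma^*(ue)=\chi\,ue$. By Lemma 1, $\delta(ue)=T_\chi w$ for some $w\in\widetilde H$. By (10), $(\gamma^*-1)w=\delta(\phi e)$ for some $\phi\in I_Z$. Now apply $T_\chi$. Since $T_\chi$ commutes with $\gamma^*$, the map $\delta$ is injective, and $\sigma^*e=e$, we obtain
$$\gamma^*(ue)-ue=(T_\chi\phi)\,e.$$
By §4.2, $\gamma^*e\in(1+I_Z)e$. Also $\gamma^*u\in I$. Therefore
$$\gamma^*u-u\equiv T_\chi\phi\pmod{I\,I_Z}.\tag{11}$$

We compute the left side. In the local ring of $A\times_RA$ at $(o,o)$, the function $u(x+y)-u(x)-u(y)$ vanishes on both axes. Since $\mathcal O_{A,o}=R\oplus I$, the intersection of the ideals of the two axes equals their product. Substituting $y=BSx$ gives
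$$\gamma^*u-u\equiv S^*B^*u\pmod{I\,I_Z}.\tag{12}$$

The ideal $I_Z$ is generated by $S^*I$, and $S$ is flat. So $I_Z\cong I\otimes_{\mathcal O_{A,o},S^*}\mathcal O_{A,o}$, and $S^*$ induces an isomorphism
$$\omega_A=I/I^2\ \xrightarrow{\ \sim\ }\ I_Z/I\,I_Z.$$
This isomorphism is $R$-linear and commutes with $\sigma^*$. Thus (11) and (12) say that
$$B^*du\in T_\chi\omega_A.$$
Restricting to the $b$-th factor of $A=J^\ell$ gives $[B_{ab}]^*df\in T_\chi\omega_J$. By (4), $B_{ab}\in\mathfrak s$. This proves Theorem C. ∎

**Remark.** Theorem C is sharp for $m=3,4$, and it is consistent with the failure of RFRS for nonuniform complex hyperbolic lattices. Consider a transvection $x\mapsto x+t\,h(x,v)v$, where $v\in\Lambda$ is primitive and isotropic and $\bar t=-t$. It satisfies the hypotheses on elements of $\Delta$ exactly when $t\in\sqrt{-3}\,\mathbb Z$ for $m=3$, or $t\in2i\mathbb Z$ for $m=4$. In rank at least $3$, it lies in $\Delta_r$ for every finite-index $\Delta$ containing it, because one of its powers is a commutator in a cusp group. The smallest admissible $t$ generates exactly $\mathfrak s$.

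## 5. Proof of Theorem A

**The inclusions (1).** Let $m\in\{3,4\}$ divide $N$. Write $\langle\,,\rangle$ for $N$ times the bilinear form of $L$, and let $h$ be its Hermitian extension to $\Lambda=L\otimes\mathfrak o$. Then $\Lambda$ is Lorentzian, $h$ takes values in $m\mathfrak o$, and $\Lambda^\vee=N^{-1}L^\vee\otimes\mathfrak o$. So $\Delta=\Gamma_L(N)$ lies in $\Gamma_\Lambda(1)$.

For $m=4$ we must check (2). Write $v=a+ib$ with $a,b\in N^{-1}L^\vee$. Put $\alpha=\gamma a-a$ and $\beta=\gamma b-b$, which lie in $L$. Since $\gamma$ is an isometry, $\langle\alpha,b\rangle+\langle a,\beta\rangle+\langle\alpha,\beta\rangle=0$. Hence
$$\operatorname{Im}h(\gamma v,v)=\langle\beta,a\rangle-\langle\alpha,b\rangle=2\langle\beta,a\rangle+\langle\alpha,\beta\rangle\in2\mathbb Z.$$

Theorem C now gives $\Delta_r\le\Delta\cap\Gamma_\Lambda(\mathfrak s)$. Since $\mathfrak s\cap\mathbb Z=p\mathbb Z$, this intersection is $\Gamma_L(pN)$. This proves (1), and part 1 follows at once.

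**Part 2.** We use restriction of scalars, as suggested in [AS, §4]. Let $(L,b)$ be Lorentzian over a totally real field $F$. Then $L'=(L,\operatorname{Tr}_{F/\mathbb Q}b)$ is Lorentzian over $\mathbb Z$, because its signature is the sum of the signatures of $b$ at the real places. The groups $\mathrm O(L)\cap\Gamma_{L'}(3^k)$, $k\ge1$, are congruence subgroups of $\mathrm O(L)$ with trivial intersection. By (1), they form a RFRS tower.

**Part 3.** Let $\mathcal O=\mathcal O_d$ have discriminant $D$. Let $L$ be the lattice of Hermitian matrices
$$x=\begin{pmatrix}a&z\\ \bar z&c\end{pmatrix},\qquad a,c\in\mathbb Z,\ z\in\mathcal O,$$
with $b(x,x)=-2\det x$. It has signature $(3,1)$. Its dual is obtained by allowing $z\in\mathcal O/\sqrt D$. The group $\mathrm{SL}_2(\mathcal O)$ acts on $L$ by isometries through $\rho(g)x=gx\bar g^{\,t}$.

Put $\Omega=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$. Every $x\in L^\vee$ can be written as $x=Y+z\Omega$ with $Y\in M_2(\mathbb Z)$. Let $3\mid N$, and let $g=1+NB$ lie in the principal congruence subgroup $\Gamma(N)\le\mathrm{SL}_2(\mathcal O)$. Using $g\Omega g^t=\Omega$, we find
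$$\frac{\rho(g)x-x}{N}=BY+Y\bar B^t+N\,BY\bar B^t+z\,g\,\Omega\,(\bar B-B)^t.\tag{13}$$
The entries of $\bar B-B$ lie in $\sqrt D\,\mathbb Z$. So (13) is an integral Hermitian matrix, and $\rho(\Gamma(N))\le\Gamma_L(N)$.

If $g\in\Gamma(N)_r$, then (1) shows that (13) vanishes modulo $3$ for every $x\in L^\vee$. Taking $x=\operatorname{diag}(1,0)$ and $x=\operatorname{diag}(0,1)$ gives
$$B_{12}\equiv B_{21}\equiv B_{11}+\bar B_{11}\equiv B_{22}+\bar B_{22}\equiv0\pmod 3.$$
Taking $x=\Omega/\sqrt D$ gives $\bar B\equiv B\pmod3$. Therefore $B\equiv0\pmod 3$, and so $\Gamma(N)_r\le\Gamma(3N)$. ∎

## 6. Proof of Theorem B

Let $m=p$ if $p$ is odd, and $m=4$ if $p=2$, so that $K\subset E$. Choose a prime $\mathfrak p$ of $F$ with $\mathfrak p^2\mid p$. We extend ideals to $\mathcal O_E$ without changing notation.

Let $\mathfrak D$ be the different of $E/K$. Put $\mathfrak e=(1)$ if $p$ is odd, and let $\mathfrak e$ be the different of $E/F$ if $p=2$. The ramification hypothesis is used only to prove
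$$\mathfrak e\,\mathfrak p\mid\mathfrak s.\tag{14}$$
For odd $p$, this holds because $\mathfrak p^2\mid(p)=\mathfrak s^2$. For $p=2$, we have $\mathfrak p\mid(1+i)$. So for each $a$ in the fractional ideal $\mathfrak p^{-1}$ of $F$, the element $x=a(1+i)$ is integral. The different $\mathfrak e$ divides $x-\bar x=2ia$. Hence $\mathfrak e\mid2\mathfrak p^{-1}$, which is (14).

For each $j\ge0$, choose a totally positive $c_j\in\mathcal O_F$ with $(c_j)=\mathfrak p^j\mathfrak t_j$, where $\mathfrak t_j$ is integral and prime to $p$. The narrow class group is finite, so we can arrange that all the $\mathfrak t_j$ divide one ideal $\mathfrak t$ prime to $p$. Define
$$\Gamma_j=\Gamma_L(m\,\mathfrak D\,\mathfrak e\,\mathfrak t\,\mathfrak p^j).$$
These are nested congruence subgroups with trivial intersection. We show that $(\Gamma_j)_r\le\Gamma_{j+1}$.

Let $h$ be the form on $L$. Let $\Lambda_j$ be $L$, regarded as an $\mathfrak o$-module, with the form
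$$h_j=\operatorname{Tr}_{E/K}(mc_jh).$$
This form takes values in $m\mathfrak o$. It is Lorentzian, because its signature at a place of $K$ is the sum of the signatures of $h$ at the places above. Its dual lattice is $\Lambda_j^\vee=(mc_j\mathfrak D)^{-1}L^\vee$. Consequently
$$(\gamma-1)\Lambda_j^\vee\subset\mathfrak eL\qquad\text{for }\gamma\in\Gamma_j.$$
In particular, $\Gamma_j\le\Gamma_{\Lambda_j}(1)$.

When $m=4$, we must check (2). Let $\gamma\in\Gamma_j$ and $v\in\Lambda_j^\vee$. Put $\lambda=\gamma v-v\in\mathfrak eL$ and $z=4c_jh(\lambda,v)$. Let $\mathfrak d$ be the different of $F/\mathbb Q$. Transitivity of differents gives $2\mathfrak D=\mathfrak e\mathfrak d$, so
$$z\in\mathfrak e\mathfrak D^{-1}=2\mathfrak d^{-1}\mathcal O_E.$$
Since $\gamma$ is unitary, $z+\bar z=-4c_jh(\lambda,\lambda)\in4\mathcal O_F$. Hence
$$\eta:=\frac{z-\bar z}{2i}=\frac zi-\frac{z+\bar z}{2i}\ \in\ F\cap2\mathfrak d^{-1}\mathcal O_E=2\mathfrak d^{-1}.$$
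Thus $\operatorname{Im}h_j(\gamma v,v)=\operatorname{Tr}_{F/\mathbb Q}\eta$ is even, as required.

Theorem C now gives
$$(\Gamma_j)_r\ \le\ \Gamma_j\cap\Gamma_L(m\,\mathfrak D\,\mathfrak s\,\mathfrak t_j\,\mathfrak p^j)\ =\ \Gamma_L(m\,\mathfrak D\,\mathfrak s\,\mathfrak t\,\mathfrak p^j)\ \le\ \Gamma_{j+1}.$$
The equality holds because $\mathfrak e\mid\mathfrak s$, $\mathfrak t_j\mid\mathfrak t$, and $\mathfrak t$ is prime to $\mathfrak s$. The last inclusion is (14). So the $\Gamma_j$ form a RFRS tower.

Finally, suppose that $E$ has $w>6$ roots of unity. If a prime $p\ge5$ divides $w$, then $p$ ramifies in $\mathbb Q(\cos(2\pi/p))\subset F$. Otherwise $w$ is divisible by $8$, $9$ or $12$. In these cases $F$ contains $\sqrt2$, $\cos(2\pi/9)$ or $\sqrt3$, and the hypothesis holds with $p=2$, $3$ or $3$, respectively. ∎

## 7. Proof of the Corollary

Kielak [Ki, Theorem 5.3] proved that an infinite finitely generated RFRS group with vanishing first $\ell^2$-Betti number has a finite-index subgroup mapping onto $\mathbb Z$ with finitely generated kernel. Agol [Ag, Theorem 5.1] proved that an orientable finite-volume hyperbolic $3$-manifold with RFRS fundamental group has a finite cover that fibers over the circle. As recorded in [AS, §1], both proofs produce a term of the given RFRS tower. Both conclusions pass to all later terms.

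Lattices in $\mathrm{PO}(n,1)$ have vanishing first $\ell^2$-Betti number for $n\ge3$. So parts 1 and 2 follow from parts 2 and 3 of Theorem A.

For part 3, a cyclotomic CM field other than $\mathbb Q(i)$ and $\mathbb Q(\sqrt{-3})$ has more than six roots of unity. Its lattices of simplest type are cocompact, because the form is definite at some place, and they are virtually RFRS by Theorem B. Over the two remaining fields, an indefinite Hermitian form in at least three variables is isotropic, so the lattices are nonuniform. They then contain nonabelian torsion-free nilpotent subgroups and are not virtually RFRS [AS, §3.3]. ∎
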